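\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumitem,fullpage}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{conj}[lemma]{Conjecture}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{hyp}{Hypothesis (Fin)}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\w}{\mathfrak w}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Br}{Br}
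\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\vol}{vol}
\numberwithin{equation}{section}

\title{0-cycles of degree one on almost all double covers of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix $r\ge2$ and $d\ge3$, and consider the double covers $at^2=F(x_0,\dots,x_r)$ of $\PP^r_\Q$, where $F$ is an integral form of degree $2d$. We let the bound on the coefficients of $F$, and then the bound on $a$, tend to infinity. Assuming the finiteness of Tate--Shafarevich groups of hyperelliptic Jacobians, we prove that $100\%$ of the everywhere locally soluble members have a 0-cycle of degree one, and in fact a closed point of odd degree at most $d$. This confirms, with density one, a prediction of Colliot-Th\'el\`ene's conjecture on 0-cycles. No relation between $r$ and $d$ is required, so the result applies to K3 surfaces of degree $2$ and to simply connected varieties of general type in every dimension at least $2$.
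\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Hasse principle for rational points.}
Let $X$ be a smooth, projective, geometrically integral variety over $\Q$. Deciding whether $X(\A_\Q)\neq\emptyset$ implies $X(\Q)\ne\emptyset$ is usually out of reach for an individual $X$, but there has been much progress for varieties chosen at random. Browning, Le Boudec and Sawin \cite{BLS} proved the Hasse principle for almost all Fano hypersurfaces of dimension at least $3$, and Browning and Zanoli \cite{BZ} have done so for cubic surfaces. Skorobogatov and Sofos \cite{SS} obtained results for random conic bundles. For random hypersurfaces of general type the expected behaviour is the opposite one: almost all of them should have no rational point \cite{PV}.

\subsection{The Hasse principle for 0-cycles.}
For 0-cycles, no such dependence on the geometry is expected. Conjecture (E), which goes back to Colliot-Th\'el\`ene, Sansuc, Kato and Saito (see \cite{CT95, HW}), asserts that the Brauer--Manin obstruction governs 0-cycles on every smooth projective variety. One of its basic consequences is the following.

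\begin{conj}[{see \cite[Conjecture 1.2]{CTSS}}]\label{conj}
If $X(\A_\Q)^{\Br}\neq\emptyset$, then $X$ has a 0-cycle of degree $1$.
\end{conj}

Balestrieri and Berg \cite{BB} constructed descent and \'etale-Brauer sets for 0-cycles, which satisfy
\begin{equation}\label{eq:chain}
Z_0^1(X)\subset Z_0^1(X_{\A_\Q})^{\mathrm{et},\Br}\subset Z_0^1(X_{\A_\Q})^{\Br},
\end{equation}
and proposed them as a means of testing Conjecture (E). These sets were refined in \cite{BGNSST}.

Most of the evidence for Conjecture \ref{conj} concerns curves, homogeneous spaces and fibrations in rationally connected varieties; see \cite{HW}. The results for arbitrary K3 and Enriques surfaces in \cite{Ier, BB} assume Skorobogatov's conjecture on rational points. Swinnerton-Dyer's method treats certain Kummer surfaces and pencils of genus one curves; see \cite{HS, CTS}. Recently, Colliot-Th\'el\`ene, Scavia and Skorobogatov \cite{CTSS} treated certain surfaces of general type $y^2=f_1(x_1)f_2(x_2)$, assuming the finiteness of Tate--Shafarevich groups. Their proof uses the fact that these surfaces are quotients of products of curves. A double plane with smooth branch curve comes with none of these structures.

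\subsection{Main results.}
Fix integers $r\ge2$ and $d\ge3$, and put $n:=2d$. For a non-zero integer $a$ and a form $F\in\Z[x_0,\dots,x_r]$ of degree $n$, let
\[ X_{a,F}:\quad at^2=F(x_0,\dots,x_r)\qquad\text{in }\PP(1,\dots,1,d). \]
When smooth, $X_{a,F}$ is geometrically simply connected. It is a K3 surface if $(r,d)=(2,3)$, and it is of general type if $d>r+1$. We work under the following special case of the Tate--Shafarevich conjecture.

\begin{hyp}
If $J$ is the Jacobian of a hyperelliptic curve of genus $d-1$ over $\Q$ and $\Sel_2(J)$ has order $2$, then $\Sha(J)[2^\infty]$ is finite.
\end{hyp}

A finiteness theorem for Tate--Shafarevich groups due to OpenAI is quoted in \cite{Par}. We have not seen it, and we keep (Fin) as an explicit assumption. It is used only in Proposition \ref{prop:twist}.

\begin{thm*}[Theorem \ref{thm:main}]
Assume \textup{(Fin)}. Let $N(A,H)$ be the number of pairs $(a,F)$ with $0<|a|\le A$ and $\|F\|\le H$ such that $X_{a,F}$ is smooth and $X_{a,F}(\A_\Q)\ne\emptyset$. Let $N_{\rm fail}(A,H)$ be the number of these for which $X_{a,F}$ has no closed point of odd degree at most $d$. Then
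\[ \lim_{A\to\infty}\ \limsup_{H\to\infty}\ \frac{N_{\rm fail}(A,H)}{N(A,H)}=0. \]
\end{thm*}

Every $X_{a,F}$ has a 0-cycle of degree $2$. Hence Conjecture \ref{conj} holds for $100\%$ of these varieties. The theorem is false for $r=1$: Bhargava, Gross and Wang \cite{BGW} showed that a positive proportion of everywhere locally soluble hyperelliptic curves have no point of odd degree.

This falls short of Conjecture (E) for these varieties. The result is statistical, the coefficient $a$ must be allowed to vary, the local hypothesis concerns points rather than 0-cycles, and we do not prove weak approximation.

To prove the theorem, we cut $X_{a,F}$ by the lines through $(1:0:\dots:0)$ and look for a hyperelliptic section with a $2$-Selmer group of order $2$. There are three steps.

In \S\ref{sec:twist} we compare four quadratic twists of one curve. Deducing solubility from a small Selmer group is Swinnerton-Dyer's idea \cite{SD}, and lowering the Selmer rank by twisting is the method of Mazur and Rubin \cite{MR}, as in \cite{HS}. Using four twists allows us to avoid any information on root numbers.

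In \S\ref{sec:count} we bound the average size of Selmer groups for polynomials with one given large leading coefficient. The parametrisation by self-adjoint operators is due to Bhargava and Gross \cite{BG} and, in even degree, to Shankar and Wang \cite{SW}; these papers treat monic polynomials. Encoding the leading coefficient by a rank one congruence, and handling that congruence by Fourier analysis, are ideas of Swaminathan \cite{Swa} and of Bhargava, Shankar and Swaminathan \cite{BSS}, who treated binary quartics. The adelic form of the count follows Poonen \cite{Poo}. We need a cusp estimate valid in every even degree, which is Proposition \ref{prop:cusp}.

In \S\ref{sec:covers} we pass from a positive proportion of curves to almost all double covers. This uses a second moment over the sections, in the spirit of \cite{SS}.

\subsection{Notation and terminology.}
We write $\|F\|$ for the largest absolute value of a coefficient of $F$, and densities refer to this height. For a polynomial $f$ of degree $n$, we write $\Delta(f)$ for the discriminant of the associated binary form. If $f$ is separable, $C_{a,f}$ is the smooth projective curve $at^2=f(x)$, of genus $d-1$, and $J_{a,f}$ is its Jacobian. The unramified subgroup of $H^1(\Q_p,-)$ is $H^1_{\rm ur}$. Implied constants may depend on $n$ and $r$.

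Let $\cE_P$ be the set of $f\in\Z[x]$ of degree $n$ whose Galois group is not $S_n$, or for which $p^2\mid\Delta(f)$ for some prime $p>P$. Hilbert's irreducibility theorem and the tail estimate of Bhargava, Shankar and Wang \cite{BSW} give
\begin{equation}\label{eq:BSW}
\lim_{P\to\infty}\ \limsup_{H\to\infty}\ H^{-(n+1)}\,\#\{f\in\cE_P:\|f\|\le H\}=0.
\end{equation}

\section{0-cycles on twists of a hyperelliptic curve}\label{sec:twist}

In this section, we give a numerical criterion for one of four twists of a curve to have a 0-cycle of degree $1$.

Let $f$ be a separable polynomial of degree $n$ over a field $K$ of characteristic $0$. Let $L:=K[x]/(f)$ and let $\theta\in L$ be the class of $x$. Put
\[ Z:=\ker(N:R_{L/K}\mu_2\to\mu_2),\qquad M:=Z/\mu_2. \]
Thus $Z$ consists of the even subsets of the set of roots, and $M$ of the even subsets modulo complementation. The odd subsets modulo complementation form a torsor under $M$, with class $\w\in H^1(K,M)$. We recall the following facts from \cite{PSch} and \cite[\S3.1]{CTSS}.
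\begin{enumerate}[label=(\roman*)]
\item For every $a\in K^\times$ we have $J_{a,f}[2]=M$. The Weil pairing is the parity of the intersection.
\item The image of $\w$ in $H^1(K,J_{a,f})$ is the class of $\Pic^1_{C_{a,f}}$.
\item If $f$ has a root in $K$, then $\w=0$. If $f$ has Galois group $S_n$, then $\w\ne0$ and $M(K)=0$.
\end{enumerate}
The definition of $Z$ gives an exact sequence
\begin{equation}\label{eq:Z}
0\to\mu_2/N\mu_2(L)\to H^1(K,Z)\to L^\times/L^{\times2}\xrightarrow{N}K^\times/K^{\times2},
\end{equation}
and the image of $-1$ in $H^1(K,Z)$ lifts $\w$. The extension $0\to\mu_2\to Z\to M\to0$ is dual to the one defining $\w$. Hence $\xi\in H^1(K,M)$ lifts to $H^1(K,Z)$ if and only if $\xi\cup\w=0$.

For $K=\Q_v$, let $\cL_v(a,f)\subset H^1(\Q_v,M)$ be the image of the Kummer map of $J_{a,f}$. It is its own annihilator under the cup product. If $C_{a,f}(\Q_v)\neq\emptyset$, then it contains $\w$, and so all its elements lift to $H^1(\Q_v,Z)$.

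\begin{defn}
A polynomial $f\in\Z_p[x]$ of degree $n$ has \emph{type 0} (respectively, \emph{type 1}) if its reduction modulo $p$ is separable of degree $n$, with irreducible factors of degrees $1,n-1$ (respectively, $1,1,n-2$).
\end{defn}

\begin{lemma}\label{lem:local}
Let $p>n^2$, let $f\in\Z_p[x]$ have degree $n$, and let $a\in\Q_p^\times$.
\begin{enumerate}
\item If $a$ is a unit and $p^2\nmid\Delta(f)$, then $C_{a,f}(\Q_p)\ne\emptyset$ and $\cL_p(a,f)=H^1_{\rm ur}$.
\item If $v_p(a)=1$ and $p\nmid\Delta(f)$, then $\cL_p(a,f)\cap H^1_{\rm ur}=0$.
\item If $f$ has type $i$, then $C_{a,f}(\Q_p)\neq\emptyset$, $\w=0$, $\dim H^1_{\rm ur}=i$ and $\dim H^1(\Q_p,M)=2i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $J:=J_{a,f}$.

(1) The equation defines a regular proper model. Its special fibre is geometrically integral with at most one node, and it has a smooth $\F_p$-point by the Weil bound. The N\'eron model of $J$ has connected special fibre, so $J(\Q_p^{\rm nr})$ is $2$-divisible. Hence $\cL_p(a,f)\subset H^1_{\rm ur}$, and both groups have order $|M(\Q_p)|$.

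(2) Some element of inertia acts as $-1$ on the $2$-adic Tate module, so $J(\Q_p^{\rm nr})[2^\infty]=J[2]$. Every non-zero class in $J(\Q_p)/2$ is therefore represented by a point of order $2$. Such a point has no half over $\Q_p^{\rm nr}$.

(3) The polynomial $f$ has a root in $\Q_p$, which gives the first two claims. Frobenius fixes this root, so it exchanges no subset with its complement. It has $i+2$ orbits, at least one of which has odd length. Thus $\dim M(\Q_p)=i$, and the rest follows by local duality.
\end{proof}

\begin{defn}\label{def:datum}
A \emph{twisting datum} consists of
\begin{itemize}
\item a finite set $S$ of places containing $\infty$ and all primes $p\le n^2$;
\item squarefree integers $a_0,a_1,a_2,a_3$ with the same class in $\Q_v^\times/\Q_v^{\times2}$ for every $v\in S$;
\item primes $q_1,q_2,q_3\notin S$ such that $q_i\mid a_j$ if and only if $i=j$.
\end{itemize}
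Let $Q$ be the set of primes outside $S$ dividing $a_0a_1a_2a_3$. A separable polynomial $f$ of degree $n$ over $\Z_v$, where $\Z_\infty:=\R$, is \emph{admissible at $v$} if
\begin{itemize}
\item $C_{a_0,f}(\Q_v)\ne\emptyset$, when $v\in S$;
\item $f$ has type 1, when $v\in\{q_1,q_2,q_3\}$;
\item $f$ has type 0, when $v$ is any other prime of $Q$;
\item $p^2\nmid\Delta(f)$, when $v=p\notin S\cup Q$.
\end{itemize}
A polynomial $f\in\Z[x]$ is \emph{admissible} if it is admissible at every place and has Galois group $S_n$. A separable $f\in\Z[x]$ of degree $n$ is \emph{good} if one of the four curves $C_{a_i,f}$ has a 0-cycle of degree $1$.
\end{defn}

For admissible $f$, let $\Sel(f)\subset H^1(\Q,M)$ be the group of classes that lie in $\cL_v(a_0,f)$ for $v\in S$ and are unramified outside $S$. Let $\nu(f)$ be the number of elements of $\Sel(f)\setminus\langle\w\rangle$. Let $\nu_0(f)$ be the number of these that vanish at each of $q_1,q_2,q_3$.

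\begin{prop}\label{prop:twist}
Assume \textup{(Fin)}. If $f$ is admissible and not good, then $\nu(f)+2\nu_0(f)\ge6$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:local}, all four curves are everywhere locally soluble and $\Sel_2(J_{a_0,f})=\Sel(f)$. For $i\ge1$, the local conditions defining $\Sel_2(J_{a_i,f})$ differ from those of $\Sel(f)$ only at $q_i$. All four groups contain $\w\neq0$.

None of them equals $\langle\w\rangle$. Indeed, suppose that $\Sel_2(J)=\langle\w\rangle$ for $J=J_{a_i,f}$. By (Fin) and local solubility, $\Sha(J)[2]$ has even dimension \cite[Theorem 8 and Corollary 12]{PSt}, so it vanishes. Then $\Pic^1_{C_{a_i,f}}$ has a rational point. The obstruction in $\Br\Q$ to representing this point by a divisor is locally trivial, hence zero. This makes $f$ good.

Thus $\dim\Sel(f)\ge2$. If the dimension is at least $3$, then $\nu(f)\ge6$. If it is $2$, then $\nu(f)=2$, and it suffices to show that $\Sel(f)$ vanishes at each $q_i$.

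Suppose that it does not vanish at $q=q_i$. Let $\Sel^q$ be the group obtained by dropping the condition at $q$. By reciprocity, the image of $\Sel^q$ in the two-dimensional space $H^1(\Q_q,M)$ is isotropic. It contains the line $H^1_{\rm ur}$, so it equals this line. By Lemma \ref{lem:local}(2), $\Sel_2(J_{a_i,f})$ is then the kernel of $\Sel(f)\to H^1(\Q_q,M)$. This kernel is $\langle\w\rangle$, a contradiction.
\end{proof}

\section{Selmer groups for a given leading coefficient}\label{sec:count}

In this section, we prove an unconditional upper bound for averages of Selmer groups (Proposition \ref{prop:count}). It will show that $\nu$ and $\nu_0$ have averages at most $4$ and $1/2$. Throughout, $c$ is a positive, odd, squarefree integer.

\subsection{Matrices of rank one and self-adjoint operators.}
Let $\cR_c$ be the set of symmetric $n\times n$ matrices over $\Z/c$ that have rank one modulo every prime dividing $c$. Then $|\cR_c|=\prod_{p\mid c}(p^n-1)\le c^n$.

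\begin{lemma}\label{lem:weyl}
Let $\psi$ be a faithful character of $\Z/c$ and let $y=(y_{ij})_{i\le j}$ be a vector of integers. Then
\[ \Big|\sum_{B\in\cR_c}\psi\Big(\sum_{i\le j}y_{ij}B_{ij}\Big)\Big|\le|\cR_c|\,\big(\gcd(c,y)/c\big)^{1/2}. \]
\end{lemma}

\begin{proof}
By multiplicativity we may assume that $c=p$ is prime and $y\not\equiv0$. Write $B=\epsilon uu^T$, with $\epsilon\in\F_p^\times$ and $u$ running through representatives of $\PP^{n-1}(\F_p)$. The sum equals $pN_y-|\PP^{n-1}(\F_p)|$, where $N_y$ counts the projective zeros of $\sum y_{ij}u_iu_j$. Since $0\le N_y\le(2p^{n-1}-1)/(p-1)$, its absolute value is at most $|\cR_p|/(p-1)\le|\cR_p|/\sqrt p$.
\end{proof}

Let $W$ be a non-degenerate quadratic space of dimension $n$ over $K$. Let $T$ be a self-adjoint operator on $W$ with separable characteristic polynomial $g$. Then $W$ is free of rank one over $L=K[x]/(g)$, with $T$ acting as $\theta$, and
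\[ \langle x,y\rangle=\Tr_{L/K}\big(\alpha xy/g'(\theta)\big) \]
for some $\alpha\in L^\times$. The class of $\alpha$ in $L^\times/L^{\times2}$, which we call the \emph{invariant}, classifies the pairs $(W,T)$ with given $g$. The stabiliser of $T$ in $\SO(W)$ is $Z$. The orbit of $T$ under $\mathrm O(W)(K)$ splits into $[\mu_2:N\mu_2(L)]$ orbits under $\SO(W)(K)$. By \eqref{eq:Z}, when $N\alpha$ is a square this is also the number of classes in $H^1(K,Z)$ above $\alpha$.

\begin{lemma}\label{lem:dist}
Suppose that $g$ is irreducible. If $W$ has a totally isotropic subspace $U$ of dimension $d$ on which the form $\langle x,Ty\rangle$ has rank at most $1$, then $\alpha\in K^\times L^{\times2}$.
\end{lemma}

\begin{proof}
Since $U^\perp=U$, the space $U\cap T^{-1}U$ has codimension at most $1$ in $U$. By induction, $U\cap T^{-1}U\cap\dots\cap T^{-k}U$ has codimension at most $k$. Hence there is an $x\ne0$ with $x,\theta x,\dots,\theta^{d-1}x\in U$. Then $\Tr(\alpha x^2\theta^k/g'(\theta))=0$ for $0\le k\le n-2$. By Euler's formulae, this forces $\alpha x^2\in K$.
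\end{proof}

\subsection{Lattices with a short vector.}
Fix a constant $C\ge1$. Consider a pair $(W,T)$ over $\Q$ with $g$ irreducible and $\alpha\notin\Q^\times L^{\times2}$. We call it \emph{$(c,\eta)$-cuspidal} if there are a lattice $\Lambda\subset W$ and a Euclidean norm on $W\otimes\R$ such that
\begin{enumerate}[label=(\alph*)]
\item $\Lambda$ has covolume at most $C$, and $|\langle x,y\rangle|\le C\|x\|\|y\|$ and $\|Tx\|\le C\|x\|$ for all $x,y$;
\item the forms $\langle x,y\rangle$ and $B(x,y):=c\langle x,Ty\rangle$ are integral on $\Lambda$, and $B$ has rank one modulo every prime dividing $c$;
\item $\Lambda$ has a non-zero vector of norm at most $\eta$.
\end{enumerate}

\begin{prop}\label{prop:cusp}
For $0<\eta<1$, the number of isomorphism classes of $(c,\eta)$-cuspidal pairs is $O_C(\eta^{1/2}c^n)+o(c^n)$ as $c\to\infty$.
\end{prop}

\begin{proof}
Let $s_1\le\dots\le s_n$ be the successive minima of $\Lambda$, and let $e_1,\dots,e_n$ be any basis with $\|e_i\|\ll s_i$. Its Gram matrices $\Gamma=(\langle e_i,e_j\rangle)$ and $B=(B(e_i,e_j))$ satisfy
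\[ \Gamma_{ij}\ll s_is_j,\qquad B_{ij}\ll cs_is_j. \]
As $\Gamma$ is integral and invertible, $s_is_{n+1-i}\gg1$. Minkowski's theorem gives $\prod s_i\ll1$. Hence
\[ s_is_{n+1-i}\asymp1,\qquad s_d\ll1\ll s_{d+1},\qquad \det\Gamma\ll1. \]
Write $B\equiv\epsilon uu^T\pmod c$, with $u\in(\Z/c)^n$ and with $\epsilon$ in a fixed set of representatives of $(\Z/c)^\times$ modulo squares. This set has $c^{o(1)}$ elements.

Let $o_i$ be the additive order of $u_i$. Then $\det(\Gamma)\,o_iTe_i\in\Lambda$. For $1\le k<n$ the span of $e_1,\dots,e_k$ is not stable under $T$, so
\begin{equation}\label{eq:gap}
s_{k+1}\ll s_k\max_{i\le k}o_i.
\end{equation}
If $B_{ii}=0$, then $u_i=0$, because $c$ is squarefree. Let $k\in\{0,\dots,d\}$ be maximal with $B_{11}=\dots=B_{kk}=0$. Then \eqref{eq:gap} gives $s_{k+1}\ll s_1$. Either $k=d$, or $1\le|B_{k+1,k+1}|\ll cs_{k+1}^2$. In both cases $s_1\gg c^{-1/2}$. The vector $s=(s_i)$ therefore lies in one of $c^{o(1)}$ dyadic boxes, and we fix such a box.

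Starting from one basis, we may add to each $e_j$ any combination $\sum_{i<j}m_{ij}e_i$ with integers $|m_{ij}|\le s_j/s_i$. This produces at least $\prod_{i<j}s_j/s_i$ bases of the kind considered above. They have distinct pairs $(\Gamma,B)$, since the only automorphisms of $(W,T)$ are $\pm1$. Conversely, $(\Gamma,B)$ determines $(W,T)$.

The number of possible $\Gamma$ is $O(\Pi)$, where $\Pi:=\prod_{i\le j}\max(1,s_is_j)$. The same bound holds for the number of possible $B$ in a given class modulo $c$. We have
\[ \Pi\asymp\prod_{i\le d}s_i^{-(n+2-2i)},\qquad \prod_{i<j}\frac{s_j}{s_i}\asymp\prod_{i\le d}s_i^{-2(n+1-2i)}. \]
So, if $N(s)$ is the number of classes of $B$ modulo $c$ that occur, the number of pairs belonging to the box is
\begin{equation}\label{eq:box}
\ll (s_1\cdots s_d)^{-2}N(s).
\end{equation}
Fix $\delta>0$ small in terms of $n$. We distinguish three cases.

\emph{Case 1: $s_1\ge c^{-d\delta}$.} The numbers $B_{11}/c,\dots,B_{dd}/c$ and $B_{12}/c$ lie within $O(s_1^2),\dots,O(s_d^2)$ and $O(s_1s_2)$ of $0$. We majorise these $d+1$ conditions by Fej\'er kernels of degree $O(c^{2d\delta})$ and apply Lemma \ref{lem:weyl}. This gives
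\[ N(s)\ll c^n(s_1\cdots s_d)^2s_1s_2\big(1+c^{2d(d+1)\delta+d\delta-1/2}\big). \]
Thus \eqref{eq:box} is $O(s_1c^n)$. For given $s_1$ there are $O((1+|\log s_1|)^{d-1})$ boxes. Those with $s_1\le\eta$ therefore contribute $O(\eta^{1/2}c^n)$.

For the other two cases we start from a direct count. For $i\le d$ there are $O(cs_i^2)$ values of $B_{ii}$, and each leaves $c^{o(1)}$ values of $u_i$. For $i>d$ there are $c$ values of $u_i$. This bounds \eqref{eq:box} by $c^{n+o(1)}$, so it is enough to save a fixed power of $c$.

\emph{Case 2: $s_1<c^{-d\delta}$ and $s_d>c^{-\delta}$.} There is a $k<d$ with $s_{k+1}/s_k\gg c^\delta$. By \eqref{eq:gap}, some $i\le k$ has $o_i\gg c^\delta$. The number $\epsilon u_iu_{d+1}/c$ must lie within $O(s_is_{d+1})=O(c^{-\delta})$ of an integer. As $u_{d+1}$ varies, this number runs uniformly through $o_i^{-1}\Z/\Z$. Hence only $O(c^{1-\delta})$ values of $u_{d+1}$ are possible.

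\emph{Case 3: $s_1<c^{-d\delta}$ and $s_d\le c^{-\delta}$.} For large $c$, the vectors $e_1,\dots,e_d$ span a totally isotropic subspace. By Lemma \ref{lem:dist}, the block $(B_{ij})_{i,j\le d}$ has rank at least $2$. Its entries are less than $c$ in absolute value, and its $2\times2$ minors are divisible by $c$.

Suppose first that $B_{ii}B_{jj}-B_{ij}^2=mc\neq0$ for some $i<j\le d$. Then $B_{ii}B_{jj}\ne0$, since otherwise $c\mid B_{ij}$ and so $B_{ij}=0$. There are $O(cs_i^2s_j^2)$ values of $m\neq0$ and $O(cs_is_j)$ values of $B_{ij}$. By the divisor bound, each choice leaves $c^{o(1)}$ values of $(B_{ii},B_{jj})$. Compared with the direct count, we gain a factor $s_is_jc^{o(1)}\le c^{-2\delta+o(1)}$.

Suppose instead that $B_{ij}^2=B_{ii}B_{jj}$ for all $i,j\le d$. Some other $2\times2$ minor of the block is non-zero, so $|B_{ii}|\gg c^{1/2}$ for some $i\le d$. Hence $cs_i^2\gg c^{1/2}$. Since the rank is at least $2$, there is another $j\le d$ with $B_{jj}\ne0$. The product $B_{ii}B_{jj}$ is a square, so each value of $B_{jj}$ leaves $O((cs_i^2)^{1/2})$ values of $B_{ii}$. We gain a factor $O(c^{-1/4})$.
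\end{proof}

\subsection{The upper bound.}
Let $\Sigma$ be a finite set of places containing $\infty$ and all primes $p\le n$. For $v\in\Sigma$, let $U_v$ be a closed ball, or a closed cube if $v=\infty$, of separable monic polynomials of degree $n$ over $\Q_v$. We assume that $U_v$ is \emph{small}. By this we mean that the algebras $\Q_v[x]/(g)$ for $g\in U_v$ are identified with one algebra, in which the root $\theta(g)$ varies continuously and $g'(\theta(g))$ has constant square class. Then $Z$ and $M$ are constant on $U_v$. Fix subgroups $\cL_v\subset H^1(\Q_v,M)$ that contain $\w$ and lie in the image of $H^1(\Q_v,Z)$.

For $c$ prime to $\Sigma$, let $\mathcal P_c$ be the set of monic $g\in\Q[x]$ with Galois group $S_n$ such that
\[ g\in U_v\quad(v\in\Sigma),\qquad cg\in\Z_p[x]\ \text{ and }\ p^2\nmid\Delta(cg)\quad(p\notin\Sigma). \]
Let $\Sel_\cL(g)\subset H^1(\Q,M)$ be the group of classes that lie in $\cL_v$ for $v\in\Sigma$ and are unramified elsewhere.

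\begin{prop}\label{prop:count}
There is a constant $\kappa_\Sigma=\prod_{p\notin\Sigma}(1+O(p^{-2}))$, depending only on $n$ and $\Sigma$, such that
\[ \limsup_{c\to\infty}\ c^{-n}\sum_{g\in\mathcal P_c}|\Sel_\cL(g)\setminus\langle\w\rangle|\ \le\ 4\kappa_\Sigma\prod_{v\in\Sigma}\vol(U_v)\frac{|\cL_v|}{|M(\Q_v)|}. \]
\end{prop}

\begin{proof}
\emph{Step 1: from Selmer elements to orbits.} Let $g\in\mathcal P_c$, let $f:=cg$, and let $\xi\in\Sel_\cL(g)\setminus\langle\w\rangle$. At $p\notin\Sigma$, the inertia group $I$ acts on the roots trivially or through a transposition, so $Z^I\to M^I$ is surjective. As $H^2(\F_p,\mu_2)=0$, unramified classes of $M$ lift to unramified classes of $Z$. Hence $\xi$ lifts everywhere locally. By the Hasse principle for $\Br\Q$, it lifts to some $\zeta\in H^1(\Q,Z)$.

Multiplying $\zeta$ by the class of a suitable rational number, we make it unramified outside $\Sigma$. We may still multiply by $\Sigma$-units. Since $M(\Q)=0$, this gives $2^{|\Sigma|}$ distinct lifts. By \eqref{eq:Z}, the image $\alpha\in L^\times/L^{\times2}$ of each lift has square norm and does not lie in $\Q^\times L^{\times2}$. To $\alpha$ we attach the pair
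\[ W=L,\qquad\langle x,y\rangle=\Tr(\alpha xy/f'(\theta)),\qquad T=\theta, \]
whose invariant is $\alpha/c$. We call the corresponding $\SO(W)(\Q)$-orbits \emph{relevant}. There are at least $2^{|\Sigma|}\sum_g|\Sel_\cL(g)\setminus\langle\w\rangle|$ relevant orbits.

For $v\in\Sigma$, let $\tilde\cL_v\subset H^1(\Q_v,Z)$ be the inverse image of $\cL_v$. Call a local orbit \emph{allowed} if its invariant comes from $\tilde\cL_v$. This condition is stable under scaling the invariant by $\Q_v^\times$, so relevant orbits are allowed. Since $\w\in\cL_v$, there are exactly $|\tilde\cL_v|$ allowed orbits above each $g\in U_v$, counting all quadratic spaces together. The exact sequence
\[ 0\to\mu_2\to Z(\Q_v)\to M(\Q_v)\to\Q_v^\times/\Q_v^{\times2}\to\tilde\cL_v\to\cL_v\to0 \]
gives
\begin{equation}\label{eq:mass}
\prod_{v\in\Sigma}\frac{|\tilde\cL_v|}{|Z(\Q_v)|}=2^{|\Sigma|}\prod_{v\in\Sigma}\frac{|\cL_v|}{|M(\Q_v)|}.
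\end{equation}

\emph{Step 2: lattices outside $\Sigma$.} Let $p\notin\Sigma$. We claim that $W\otimes\Q_p$ has a self-dual lattice preserved by $cT$, on which $cT$ has rank one modulo $p$ if $p\mid c$.

Since $f\not\equiv0\pmod p$ and $p>n$, there is an $x_0\in\Z_p$ with $f(x_0)$ a unit. The element $\vartheta:=1/(\theta-x_0)$ is a root of $f_1(x):=x^nf(x_0+1/x)$. This polynomial has unit leading coefficient and discriminant $\Delta(f)$. So $O:=\Z_p[\vartheta]$ is the maximal order, and its different $\mathfrak d$ is generated by $f_1'(\vartheta)=-\vartheta^{n-2}f'(\theta)$.

As $n$ is even and $\alpha$ has even valuations, $f'(\theta)\alpha^{-1}\mathfrak d^{-1}=\mathfrak a^2$ for a fractional ideal $\mathfrak a$. This ideal is a self-dual lattice. Finally, $\theta=x_0+\vartheta^{-1}$, and $O/\vartheta O$ has order $p^{v_p(c)}$. Thus $(\mathfrak a+\theta\mathfrak a)/\mathfrak a$ has order $p^{v_p(c)}$, which proves the claim.

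The space $W$ has discriminant $(-1)^d$ and has self-dual lattices outside $\Sigma$. It is therefore split outside $\Sigma$ and determined by its completions at $\Sigma$. In particular, only finitely many spaces occur as $c$ and $g$ vary.

\emph{Step 3: test functions.} Fix one such $W$, together with an integral lattice $\Lambda_0$ that is self-dual outside $\Sigma$ and a Euclidean norm $\|\cdot\|_0$ on $W\otimes\R$. Let $G:=\SO(W)$ act by conjugation on the space $V$ of self-adjoint operators. We use the measures on $G(\Q_v)$ and $V(\Q_v)$ given by invariant top forms that are generators over $\Z[1/\Sigma]$. For $\Phi_v\ge0$ on $V(\Q_v)$, put
\[ O_v(T):=\int_{G(\Q_v)}\Phi_v(h^{-1}\cdot T)\,dh. \]
The usual change of variables (as in \cite{BG, SW}) reads
\begin{equation}\label{eq:jac}
\int_{V(\Q_v)}\Phi_v=|j|_v\int\sum_{\text{orbits $T$ above }g}\frac{O_v(T)}{|Z(\Q_v)|}\,dg,
\end{equation}
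where $j\in\Z[1/\Sigma]^\times$ is a constant. Indeed, in orthonormal coordinates, the map $G\times\{\text{diagonal matrices}\}\to V$ and the map from diagonal matrices to their characteristic polynomials both have the Vandermonde determinant as Jacobian, up to a unit of $\Z[1/2]$.

For finite $v\in\Sigma$, let $\phi_v$ be the indicator function of $U_v$. Let $\phi_\infty$ be a continuous majorant of the indicator function of $U_\infty$, supported on a slightly larger small cube. For $v\in\Sigma$, choose a continuous, compactly supported $\Phi_v\ge0$ such that $O_v(T)=\phi_v(g)$ on allowed orbits and $O_v(T)=0$ on the others. Such a function exists. Each allowed orbit moves in a family $g\mapsto T(g)$, given by multiplication by $\theta(g)$. The map $(h,g)\mapsto h\cdot T(g)$ is a finite covering of its image, and we push forward the product of $\phi_v$ with a suitably normalised bump function on $G(\Q_v)$.

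For $p\notin\Sigma$, let $\Phi_p$ be $\vol(G(\Z_p))^{-1}$ times the indicator function of
\[ V(\Z_p)\quad\text{if }p\nmid c,\qquad \{T: pT\in V(\Z_p)\text{ has rank one modulo }p\}\quad\text{if }p\mid c. \]
The group $G(\Q_p)$ acts transitively on self-dual lattices. Step 2 therefore gives $O_p(T)\ge1$ for relevant $T$. Put $\Phi:=\prod_v\Phi_v$ and $\kappa_\Sigma:=\prod_{p\notin\Sigma}\vol(G(\Z_p))^{-1}$.

\emph{Step 4: unfolding.} A relevant $T_0$ has stabiliser $\{\pm1\}$ in $G(\Q)$. Hence
\begin{equation}\label{eq:unfold}
\int_{G(\Q)\backslash G(\A_\Q)}\ \sum_{T\in G(\Q)\cdot T_0}\Phi(h^{-1}\cdot T)\,dh=\frac12\prod_vO_v(T_0)\ge\frac12.
\end{equation}
Each $h\in G(\A_\Q)$ defines a lattice $h\Lambda_0\subset W$ and a norm $\|h_\infty^{-1}(\cdot)\|_0$. Let $K_\eta\subset G(\Q)\backslash G(\A_\Q)$ be the set of $h$ for which this lattice has no non-zero vector of norm less than $\eta$. It is compact by Mahler's criterion.

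Choose a positive integer $D$, divisible only by primes in $\Sigma$, such that $DT$ preserves $\Lambda_0\otimes\Z_p$ whenever $p\in\Sigma$ and $\Phi_p(T)\ne0$. Suppose that the integrand in \eqref{eq:unfold} is non-zero somewhere outside $K_\eta$. Then $(W,DT_0)$ is $(c,\eta)$-cuspidal, with a constant $C$ independent of $c$ and $\eta$. By Proposition \ref{prop:cusp}, there are $O(\eta^{1/2}c^n)+o(c^n)$ such orbits. By \eqref{eq:unfold}, the number of the remaining relevant orbits is at most
\[ 2\int_{K_\eta}\ \sum_{T\in V(\Q)}\Phi(h^{-1}\cdot T)\,dh. \]

Identify $T$ with the Gram matrix of $\langle x,Ty\rangle$ in a basis of $h\Lambda_0$. The conditions outside $\Sigma$ then say that $T$ lies in $c^{-1}\cR_c$ modulo $\mathrm{Sym}_n(\Z[1/\Sigma])$. By Lemma \ref{lem:weyl} and Weyl's criterion, these classes equidistribute as $c\to\infty$ in the compact group
\[ \prod_{v\in\Sigma}\mathrm{Sym}_n(\Q_v)\big/\mathrm{Sym}_n(\Z[1/\Sigma]), \]
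which has volume $1$. As $h$ ranges over a compact set, only finitely many lattices occur, and the test functions at $\Sigma$ form a compact family. So, uniformly on $K_\eta$,
\[ \sum_{T\in V(\Q)}\Phi(h^{-1}\cdot T)=\kappa_\Sigma|\cR_c|\Big(\prod_{v\in\Sigma}\int\Phi_v+o(1)\Big). \]

The Tamagawa number of $G$ is $2$, so $\vol(K_\eta)\le2$. We now apply \eqref{eq:jac}, use $\prod_{v\in\Sigma}|j|_v=1$, and sum over $W$. Each collection of local quadratic spaces at $\Sigma$ arises from at most one $W$. Hence the total number of relevant orbits is at most
\[ c^n\Big(4\kappa_\Sigma\prod_{v\in\Sigma}\frac{|\tilde\cL_v|}{|Z(\Q_v)|}\int\phi_v+O(\eta^{1/2})+o(1)\Big). \]
Let $c\to\infty$, then $\eta\to0$, and then $\int\phi_\infty\to\vol(U_\infty)$. The result follows from Step 1 and \eqref{eq:mass}.
\end{proof}

\section{From curves to double covers}\label{sec:covers}

In this section, we show that the four double covers attached to a twisting datum almost never fail together. Write $y=(x_1,\dots,x_r)$ and
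\[ F=bx_0^n+F_1(y)x_0^{n-1}+\dots+F_n(y),\qquad f_y(x):=F(x,y). \]
All the polynomials $f_y$ have the same leading coefficient $b$. If $b\ne0$ and $f_y$ is separable, then $C_{a,f_y}$ maps to $X_{a,F}$. Put $y_0:=(1,0,\dots,0)$.

\begin{defn}
A form $F$ is \emph{regular outside $S$} if $p^2\nmid b$ and $p^2\nmid\Delta(f_{y_0})$ for every $p\notin S$. It is \emph{flexible at $p$} if both types 0 and 1 occur among the $f_y$ with $y\in\Z_p^r$.
\end{defn}

\begin{thm}\label{thm:four}
Assume \textup{(Fin)} and fix a twisting datum. Let $\cB$ be the set of forms $F$ such that
\begin{enumerate}[label=(\roman*)]
\item $F$ is regular outside $S$ and flexible at every $p\in Q$;
\item $X_{a_0,F}(\Q_v)\ne\emptyset$ for every $v\in S$;
\item none of the four varieties $X_{a_i,F}$ has a closed point of odd degree at most $d$.
\end{enumerate}
Then $\cB$ has density zero.
\end{thm}

\begin{proof}
By Riemann--Roch, a curve of genus $d-1$ with a 0-cycle of degree $1$ has effective divisors of degrees $d-1$ and $d$. It thus has a closed point of odd degree at most $d$. So no $f_y$ is good when $F\in\cB$. Suppose that $\cB$ has positive upper density.

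\emph{Step 1: fixing the leading coefficient.} There are $\varepsilon>0$ and $e\ge1$ such that, for infinitely many $H$, at least $\varepsilon H$ integers $b$ have the following properties:
\begin{itemize}
\item $\varepsilon H\le|b|\le H$, and $v_p(b)\le e$ for all primes $p\in S$;
\item a proportion at least $\varepsilon$ of the forms with $\|F\|\le H$ and leading coefficient $b$ lie in $\cB$.
\end{itemize}
By (i), such a $b$ is squarefree outside $S$ and prime to $Q$.

By \eqref{eq:BSW}, for each $k\ge1$ there is a $P_k$ such that, for large $H$, the set $\cE_{P_k}$ has at most $\frac12\varepsilon4^{-k}H^{n+1}$ elements of height at most $kH$. At most $\frac12\varepsilon2^{-k}H$ values of $b$ are the leading coefficient of more than $2^{-k}H^n$ of these elements. We can therefore choose $b=b(H)$ avoiding all such values for $k\le k(H)$, where $k(H)\to\infty$. Along this sequence, for every $R>0$,
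\begin{equation}\label{eq:tail}
\lim_{P\to\infty}\ \limsup_{H\to\infty}\ |b|^{-n}\#\{f\in\cE_P\text{ with leading coefficient $b$ and }\|f\|\le R|b|\}=0.
\end{equation}

Passing to a subsequence, we may assume that $b$ has constant sign $b_\infty$, that $H/|b|\to\lambda$, and that $b\to(b_p)_p$ in $\widehat\Z$. Every $b_p$ is non-zero. From now on, all integral polynomials and forms have leading coefficient $b$, and all limits are taken along this sequence.

\emph{Step 2: the density of good polynomials.} Let $\Omega:=\R^n\times\widehat\Z^n$, with its Haar measure. We view it as the space of polynomials with leading coefficient $b_v$ at each place $v$. An integral $f$ defines a point of $\Omega$ through its last $n$ coefficients, which we divide by $|b|$ at the real place. The measures $|b|^{-n}\sum_f\delta_f$ converge weakly to Haar measure. After passing to a further subsequence, their restrictions to good $f$ converge to a measure with a density $\gamma:\Omega\to[0,1]$.

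Let $\cA=\prod_v\cA_v\subset\Omega$ be the set of points admissible at every place. For $v\in S$ the set $\cA_v$ is open, and its boundary lies in $\{\Delta=0\}$. For $p\notin S$ it is compact and open. Applying \eqref{eq:tail} to finitely many primes at a time gives $\prod_{p>P}\vol(\cA_p)\to1$. Hence
\begin{equation}\label{eq:sum}
\sum_p(1-\vol\cA_p)<\infty.
\end{equation}
We claim that
\begin{equation}\label{eq:sixth}
\gamma\ge1/6\quad\text{almost everywhere on }\cA.
\end{equation}

Let $\Sigma_0\supset S\cup Q$ be finite. Let $\cU\subset\Omega$ be a box defined by a closed ball or cube inside $\cA_v$ at each $v\in\Sigma_0$. We take these so small that the corresponding sets of monic polynomials $g=f/b$ are small, and that $\cL_v(a_0,f)$ is constant for $v\in S$. The latter is possible because this group has locally constant order, and points generating it deform with $f$. For $\Sigma\supset\Sigma_0$, let $\cU_\Sigma$ be the part of $\cU$ that is admissible at all places of $\Sigma$. It is a finite disjoint union of boxes of the same kind.

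We apply Proposition \ref{prop:count} to each of these boxes, with $c$ the prime-to-$\Sigma$ part of $|b|$. We take $\cL_v=\cL_v(a_0,f)$ for $v\in S$ and $\cL_v=H^1_{\rm ur}$ for $v\in\Sigma\setminus S$. The ratio $|\cL_v|/|M(\Q_v)|$ is $2^{1-d}$ at $\infty$, is $2^{d-1}$ at $2$, and is $1$ elsewhere. The product of the ratios is thus $1$. If we replace $\cL_{q_i}$ by $0$ for $i=1,2,3$, which Lemma \ref{lem:local}(3) permits, the product becomes $1/8$. Hence
\[ \sum_{f\in\cU\text{ admissible}}\big(\nu(f)+2\nu_0(f)\big)\le\big(5\kappa_\Sigma\vol(\cU_\Sigma)+o(1)\big)|b|^n. \]
As $\Sigma$ grows, $\kappa_\Sigma\to1$ and $\vol(\cU_\Sigma)\to\vol(\cU\cap\cA)$. By \eqref{eq:tail}, the number of admissible $f$ in $\cU$ is $(\vol(\cU\cap\cA)+o(1))|b|^n$. Proposition \ref{prop:twist} now gives
\[ \int_\cU\gamma\ge\Big(1-\frac56\Big)\vol(\cU\cap\cA). \]
Every open subset of $\Omega$ contains a countable family of such boxes, disjoint up to null sets, that covers almost all of its intersection with $\cA$. So the inequality holds for open sets, and then for Borel sets by outer regularity. This proves \eqref{eq:sixth}.

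\emph{Step 3: the second moment.} Let $m>2n$ be the number of coefficients of $(F_1,\dots,F_n)$. Write $\E$ for the average over the forms with $\|F\|\le H$ and leading coefficient $b$. These forms equidistribute in $\mathcal F:=[-\lambda,\lambda]^m\times\widehat\Z^m$, which we give its natural probability measure. We may assume that the limiting distribution of those in $\cB$ has a density $\beta:\mathcal F\to[0,1]$. Then $\int\beta\ge\varepsilon$.

For primitive $y\in\Z^r$, the linear map $F\mapsto f_y$ from $\Z^m$ to $\Z^n$ is surjective. If $y'$ is not proportional to $y$, then $F\mapsto(f_y,f_{y'})$ has image of finite index in $\Z^{2n}$. Indeed, in each positive degree there is a form vanishing at either one of $y,y'$ and not at the other.

Counting lattice points in the fibres, we find that $(f_y,f_{y'})$ takes a given value $(f,f')$ with probability $|b|^{-2n}\rho(f,f')$, up to an error $o(1)$ in total variation. Here $\rho$ is a constant times the product of the volume of a slice of the cube and the indicator function of a congruence condition. It is a bounded, compactly supported, almost everywhere continuous function on $\Omega^2$.

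Let $\gamma':\Omega\to[0,1]$ be continuous, and put $\chi(f):=1_{\rm good}(f)-\gamma'(f)$. It follows that
\begin{equation}\label{eq:orth}
\E\big[\chi(f_y)\chi(f_{y'})\big]\longrightarrow\int_{\Omega^2}\rho\cdot\big((\gamma-\gamma')\otimes(\gamma-\gamma')\big).
\end{equation}
Let $Y$ be a finite set of pairwise non-proportional primitive vectors. On $\cB$ we have $\chi(f_y)=-\gamma'(f_y)$. By Cauchy--Schwarz,
\[ \E\Big[1_\cB\,\frac1{|Y|}\sum_{y\in Y}\gamma'(f_y)\Big]^2\le\frac1{|Y|}+\frac1{|Y|^2}\sum_{y\ne y'}\E\big[\chi(f_y)\chi(f_{y'})\big]. \]
Let $H\to\infty$, and then let $\gamma'\to\gamma$ locally in $L^1$. By \eqref{eq:orth}, the last sum disappears. Each $f_y$ has a bounded density on $\Omega$, so \eqref{eq:sixth} gives
\begin{equation}\label{eq:second}
\int_{\mathcal F}\beta(F)\,\frac1{|Y|}\sum_{y\in Y}1_\cA(f_y)\le6|Y|^{-1/2}.
\end{equation}

\emph{Step 4: admissible lines.} For $F\in\mathcal F$, let $\pi_v(F)$ be the probability that $f_y\in\cA_v$. Here $y$ is uniform in $\Z_p^r\setminus p\Z_p^r$ if $v=p$, and in $[-1,1]^r$ if $v=\infty$. Admissibility is unchanged when $y$ is multiplied by a unit of $\Z_v$.

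Take $Y$ to be the set of primitive vectors in $[-R,R]^r$ up to sign, and let $R\to\infty$. Primitive vectors equidistribute at any finite set of places. By \eqref{eq:sum}, the conditions at the remaining places have a small effect in $L^1(\mathcal F)$, uniformly in $y$. Hence \eqref{eq:second} yields
\[ \int_{\mathcal F}\beta\prod_v\pi_v=0. \]

We show, on the other hand, that $\prod_v\pi_v>0$ almost everywhere on $\{\beta>0\}$. Conditions (i) and (ii) are closed, so they hold almost everywhere on this set. Condition (i) gives $\pi_p>0$ for $p\notin S$. For $v\in S$ and almost every $F$, the variety $X_{a_0,F}$ is smooth over $\Q_v$. By (ii), its $\Q_v$-points are then Zariski dense. One of them lies above a line with $\Delta(f_y)\ne0$, so $\pi_v>0$. Finally, $\int(1-\pi_p)=1-\vol\cA_p$. By \eqref{eq:sum}, the series $\sum_p(1-\pi_p)$ converges almost everywhere.

Thus $\beta=0$ almost everywhere, which contradicts $\int\beta\ge\varepsilon$.
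\end{proof}

\section{Some applications}

\subsection{Almost all double covers.}
We now average Theorem \ref{thm:four} over the twisting data.

\begin{lemma}\label{lem:flex}
For $p>n^2$, the forms that are not flexible at $p$ have density $O(1/p)$.
\end{lemma}

\begin{proof}
Flexibility depends only on $F$ modulo $p$, and we may fix $b\not\equiv0$. As $y$ runs through representatives of the at least $p+1$ points of $\PP^{r-1}(\F_p)$, the polynomials $f_y$ are uniformly distributed and pairwise independent. Each type has probability $\gg1$. Chebyshev's inequality gives the result.
\end{proof}

\begin{thm}\label{thm:main}
Assume \textup{(Fin)}. With the notation of the introduction,
\[ \lim_{A\to\infty}\ \limsup_{H\to\infty}\ \frac{N_{\rm fail}(A,H)}{N(A,H)}=0. \]
\end{thm}

\begin{proof}
A positive proportion of the hypersurfaces $F=0$ are smooth and everywhere locally soluble \cite[Theorem 3.6]{PV}. For such $F$, every $X_{a,F}$ is smooth and everywhere locally soluble. So it suffices to show that the pairs counted by $N_{\rm fail}$ form a vanishing proportion of all pairs $(a,F)$.

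Let $P>n^2$, and let $S$ consist of $\infty$ and the primes up to $P$. Let $I(a,F)$ be the indicator function of the pairs counted by $N_{\rm fail}$ for which $F$ is regular outside $S$ and flexible at all $p\notin S$ dividing $a$. By \eqref{eq:BSW}, the forms that are not regular outside $S$ have upper density tending to $0$ as $P\to\infty$. By Lemma \ref{lem:flex}, as $H\to\infty$ the flexibility condition removes a proportion $O(\sum_{p>P}p^{-2})$ of the pairs, uniformly in $A$. It is thus enough to prove, for fixed $P$, that the average of $I$ tends to $0$.

Let $K$ be the order of $\prod_{v\in S}\Q_v^\times/\Q_v^{\times2}$. Write $a\sim a'$ if $a$ and $a'$ have the same image in this group. Let $\E$ now denote averages over $0<|a|\le A$ and $\|F\|\le H$. Splitting the values of $a$ into classes and applying H\"older's inequality gives
\[ \big(\E_{a,F}I(a,F)\big)^4\le K^3\,\E_{a_0,\dots,a_3}\Big[1_{a_0\sim a_1\sim a_2\sim a_3}\ \E_F\prod_{i=0}^3I(a_i,F)\Big]. \]

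Call a quadruple \emph{separated} if, for each $i=1,2,3$, some prime $q_i\notin S$ divides $a_i$ exactly once and divides none of the other three. The squarefree parts of a separated quadruple lying in one class form a twisting datum. For such a quadruple, the inner average tends to $0$ as $H\to\infty$, by Theorem \ref{thm:four}.

As $A\to\infty$, a given prime $p\notin S$ can serve as $q_i$ with limiting probability $p^{-1}(1-p^{-1})^4$, independently for distinct primes. The sum of these probabilities diverges. Hence the proportion of quadruples that are not separated tends to $0$, which completes the proof.
\end{proof}

\subsection{K3 surfaces and obstruction sets.}
In the following statement, ``$100\%$'' refers to the iterated limit of Theorem \ref{thm:main}.

\begin{cor}
Assume \textup{(Fin)}. For all $r\ge2$ and $d\ge3$, the three sets in \eqref{eq:chain} are non-empty for $100\%$ of the smooth, everywhere locally soluble $X_{a,F}$. Moreover, $100\%$ of the everywhere locally soluble K3 surfaces $at^2=F(x_0,x_1,x_2)$ with $\deg F=6$ have a point over $\Q$ or over a cubic field.
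\end{cor}

\begin{proof}
A closed point of odd degree and a fibre of $X_{a,F}\to\PP^r$ over a rational point generate a 0-cycle of degree $1$. The second assertion is the case $(r,d)=(2,3)$ of Theorem \ref{thm:main}.
\end{proof}

\begin{remark}
By a diagonal argument, Theorem \ref{thm:main} also holds as a single limit, with $A=A(H)$ tending to infinity slowly enough. We do not obtain density one for a prescribed value of $a$. Our method needs sections whose $2$-Selmer rank is odd, and without twisting we have no control over this parity.
\end{remark}

\begin{thebibliography}{BGNSST}

\bibitem[BB]{BB} F. Balestrieri and J. Berg, \emph{Descent and \'etale-Brauer obstructions for 0-cycles}, arXiv:2202.08120.

\bibitem[BGNSST]{BGNSST} F. Balestrieri, A. Greven, R. Newton, S. Sankar, K. Santicola and M. Trip, \emph{Refined obstructions to local-global principles for 0-cycles}, arXiv:2605.08972.

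\bibitem[BG]{BG} M. Bhargava and B. Gross, \emph{The average size of the 2-Selmer group of Jacobians of hyperelliptic curves having a rational Weierstrass point}, in Automorphic representations and $L$-functions, Tata Inst. Fund. Res., 2013.

\bibitem[BGW]{BGW} M. Bhargava, B. Gross and X. Wang, \emph{A positive proportion of locally soluble hyperelliptic curves over $\Q$ have no point over any odd degree extension}, J. Amer. Math. Soc. 30 (2017).

\bibitem[BSS]{BSS} M. Bhargava, A. Shankar and A. Swaminathan, \emph{The second moment of the size of the 2-Selmer group of elliptic curves}, arXiv:2110.09063.

\bibitem[BSW]{BSW} M. Bhargava, A. Shankar and X. Wang, \emph{Squarefree values of polynomial discriminants II}, arXiv:2207.05592.

\bibitem[BLS]{BLS} T. Browning, P. Le Boudec and W. Sawin, \emph{The Hasse principle for random Fano hypersurfaces}, Ann. of Math. 197 (2023).

\bibitem[BZ]{BZ} T. Browning and A. Zanoli, \emph{$99.99\%$ of cubic surfaces have a rational point}, arXiv:2611.33932.

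\bibitem[CT]{CT95} J.-L. Colliot-Th\'el\`ene, \emph{L'arithm\'etique du groupe de Chow des z\'ero-cycles}, J. Th\'eor. Nombres Bordeaux 7 (1995).

\bibitem[CTSS]{CTSS} J.-L. Colliot-Th\'el\`ene, F. Scavia and A. Skorobogatov, \emph{Zero-cycles on surfaces dominated by products of hyperelliptic curves}, arXiv:2607.18906.

\bibitem[CTS]{CTS} J.-L. Colliot-Th\'el\`ene and A. Skorobogatov, \emph{Hasse principles from BSD for small Selmer corank}, arXiv:2612.02859.

\bibitem[HS]{HS} Y. Harpaz and A. Skorobogatov, \emph{Hasse principle for Kummer varieties}, Algebra Number Theory 10 (2016).

\bibitem[HW]{HW} Y. Harpaz and O. Wittenberg, \emph{On the fibration method for zero-cycles and rational points}, Ann. of Math. 183 (2016).

\bibitem[Ier]{Ier} E. Ieronymou, \emph{The Brauer--Manin obstruction for zero-cycles on K3 surfaces}, Int. Math. Res. Not. (2021).

\bibitem[MR]{MR} B. Mazur and K. Rubin, \emph{Ranks of twists of elliptic curves and Hilbert's tenth problem}, Invent. Math. 181 (2010).

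\bibitem[Par]{Par} \emph{The Parity Conjecture for semistable genus-$2$ Jacobians}, arXiv:2612.48326.

\bibitem[Poo]{Poo} B. Poonen, \emph{Average rank of elliptic curves (after Manjul Bhargava and Arul Shankar)}, S\'eminaire Bourbaki, Exp. 1049, Ast\'erisque 352 (2013).

\bibitem[PSch]{PSch} B. Poonen and E. Schaefer, \emph{Explicit descent for Jacobians of cyclic covers of the projective line}, J. reine angew. Math. 488 (1997).

\bibitem[PSt]{PSt} B. Poonen and M. Stoll, \emph{The Cassels--Tate pairing on polarized abelian varieties}, Ann. of Math. 150 (1999).

\bibitem[PV]{PV} B. Poonen and J. F. Voloch, \emph{Random Diophantine equations}, in Arithmetic of higher-dimensional algebraic varieties, Progr. Math. 226, 2004.

\bibitem[SW]{SW} A. Shankar and X. Wang, \emph{Rational points on hyperelliptic curves having a marked non-Weierstrass point}, Compos. Math. 154 (2018).

\bibitem[SS]{SS} A. Skorobogatov and E. Sofos, \emph{Schinzel Hypothesis on average and rational points}, Invent. Math. 231 (2023).

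\bibitem[Swa]{Swa} A. Swaminathan, \emph{A new parametrization for ideal classes in rings defined by binary forms, and applications}, J. reine angew. Math. 798 (2023).

\bibitem[SD]{SD} P. Swinnerton-Dyer, \emph{Rational points on certain intersections of two quadrics}, in Abelian varieties (Egloffstein, 1993), de Gruyter, 1995.

\end{thebibliography}
\end{document}
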